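\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathbf i}
\newcommand{\e}{\mathfrak e}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\even}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
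\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trf}{trf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ch}{ch}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Higher torsion as Ray--Singer torsion]{Higher Reidemeister torsion as a complex valued Ray--Singer torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A fiber bundle and a Dirac operator on its base determine an elliptic complex on the total space. For oriented fibers of odd dimension and fiberwise acyclic flat coefficients, we prove that the complex valued Ray--Singer torsion of this complex computes the higher Reidemeister torsion of the bundle, evaluated on twice the $K$-homology class of the Dirac operator. This is a Cheeger--M\"uller theorem for families which contains the phase and holds integrally. It needs neither a fiberwise Morse function nor a unitary structure.
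\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

Let $\pi:M\to B$ be a smooth fiber bundle of closed connected manifolds, with connected fibers of odd dimension $n$ and oriented vertical tangent bundle. Let $E$ be a flat complex vector bundle over $M$ which is acyclic on the fibers.

If $B$ is a point, an Euler structure makes the Reidemeister torsion a number in $\C^\times=K_1(\C)$, see \cite{T}. Its absolute value is given by the Ray--Singer torsion \cite{RS,C,M,BZ}. Burghelea and Haller \cite{BH} proposed to recover its square, with the phase, from determinants of non-selfadjoint Laplacians. Their formula was proved in \cite{SZ}, see also \cite{BH2}.

For general $B$ one has the higher Reidemeister torsion of Igusa and Klein \cite{I} and of Dwyer, Weiss and Williams \cite{DWW}. Over $S^{2k}$ it leads to elements of $K_{2k+1}(\C)$, and Karoubi's regulator maps this group to $\C^\times$. The analytic torsion forms of Bismut and Lott \cite{BL} are real, and correspond to the absolute values of these numbers only.

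We will show that the numbers themselves are products of ordinary zeta regularized determinants. Let $D$ be an operator of Dirac type on $B$. It lifts to a chain map between two vertical de Rham complexes, and the mapping cone is an elliptic complex on $M$. Twisting its Laplacians with the flat connection gives non-selfadjoint operators $\Delta_{E,q}$. When these are invertible, put
\begin{equation}\label{E:T0}
T(E,D):=\prod_q\det(\Delta_{E,q})^{(-1)^{q+1}q}\in\C^\times .
\end{equation}
Over a point this is the torsion of Cappell and Miller \cite{CM}. Our exponents are opposite to those in \cite{BH}.

On the topological side there is a number $\tau(E,\e)\in\C^\times$ for every class in the $K$-homology of $B$ equipped with an Euler structure $\e$. It is the regulator of the higher torsion, evaluated on that class. The main result, Theorem~\ref{T:main}, says that $2[D]$ has an Euler structure $\e$ with
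\begin{equation}\label{E:main0}
T(E,D)=\tau(E,\e)\qquad\text{for all fiberwise acyclic $E$.}
\end{equation}
It also expresses $T(E,D)^2$, up to a positive constant raised to the rank of $E$, in terms of an arbitrary Euler structure on $2[D]$.

Here is a plan of the paper. Section~\ref{S:prel} collects what we need about the $K$-theory of sheaves and of trace class operators. The two torsions are defined in Sections~\ref{S:top} and~\ref{S:an}. In Section~\ref{S:CM} we state the theorem, draw consequences, and work out circle bundles, where \eqref{E:T0} produces polylogarithms. The proof is in Section~\ref{S:proof}. Its idea is that the torsion of an elliptic complex depends only on the sheaves of solutions of the complex and its adjoint, and that ours are pulled back from $B$. The analytic input, Proposition~\ref{P:zeta}, is established in Section~\ref{S:zeta}, and the $K$-homology class of $D$ is identified in Section~\ref{S:Khom}.

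Some limits of the result should be stated. We do not treat even dimensional fibers or non-acyclic coefficients, and we do not compute the constant mentioned above. The higher torsion is defined after the pattern of the topological torsion in \cite{DWW}, but with the Euler characteristic in the sheaf theoretic form of Bartels and Nikolaus, see \cite{N,Ha}. Proposition~\ref{P:handle} shows that it is computed by the family of Morse complexes when there is a fiberwise handle decomposition. We do not compare it with the controlled model of \cite{DWW}, nor do we compare \eqref{E:T0} with the forms of \cite{BL}.

The earlier comparison theorems for families concern those real forms; see \cite{L} for a survey. Bismut and Goette \cite{BG} and Goette \cite{G} assume a fiberwise Morse function. Puchol, Zhang and Zhu \cite{PZZ} treat trivial coefficients. Puchol and Yan \cite{PY} treat unitary coefficients by means of generalized Morse functions. Ma and Zhang \cite{MZ} relate torsion forms to eta forms. To our knowledge, the phase of the higher torsion has not been computed analytically before.

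Several of our tools are borrowed. The $K$-theory of sheaves is Efimov's \cite{E}. Regulators were related to trace class operators by Karoubi and Connes \cite{K,CK}, see also \cite{CT,CTa}. The idea of letting elliptic complexes act on the $K$-theory of sheaves was suggested by Clausen's lectures \cite{Cl}, and sheaves of pseudolocal operators appear in \cite{RoS}. The large spectral parameter in Section~\ref{S:zeta} is used as in \cite{BFK}.

\section{Preliminaries}\label{S:prel}

In this section $X$ is a compact polyhedron. Sheaves are sheaves of complexes, and all functors on them are derived.

\subsection*{$K$-theory of sheaves}

A functor of presentable stable $\infty$-categories is \emph{strongly continuous} if it has a right adjoint which preserves colimits. We write $K$ for non-connective algebraic $K$-theory, extended to dualizable categories and strongly continuous functors \cite{E}. It satisfies additivity and is lax monoidal \cite{KNP}. So $\C$-linear categories and functors give $K(\C)$-modules and module maps. Let $\Shv(X)$ be the category of sheaves of complex vector spaces, and put $\bK(X):=K(\Shv(X))$.

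\begin{theorem}[Efimov {\cite[Theorem~6.11]{E}}]\label{T:Ef}
The natural map $\bK(X)\to K(\C)^X$ is an equivalence.
\end{theorem}

Thus $\bK^{-1}(X):=\pi_1\bK(X)$ is a generalized cohomology group of $X$. For a $K(\C)$-module $N$ we get
$$
N[X]:=\Hom_{K(\C)}(\bK(X),N)\simeq X_+\wedge N .
$$
We identify a flat vector bundle $E$ with its sheaf of parallel sections. This is a compact object of $\Shv(X)$ and so defines a point $[E]$ of $\bK(X)$. In $K(\C)^X$ this point is given by the classifying map of $E$. Evaluation at $[E]$ is a map $\ev_E:N[X]\to N$. For the trivial line bundle it is the projection $X_+\wedge N\to N$.

Let $R$ be a $\C$-algebra and $\cG$ a sheaf of right $R$-modules on $X$. Call $\cG$ \emph{admissible} if the functor
$$
\Phi_\cG:\Shv(X)\to D(R),\qquad\Phi_\cG(F):=\Gamma(X;F\otimes_\C\cG),
$$
is strongly continuous. The admissible sheaves form an essentially small stable category $\cA(X;R)$. The pairing $(\cG,F)\mapsto\Phi_\cG(F)$ induces a map
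\begin{equation}\label{E:char}
K(\cA(X;R))\to K(R)[X],
\end{equation}
natural in $X$ and $R$. Its composition with $\ev_E$ is induced by the functor $\cG\mapsto\Gamma(X;E\otimes\cG)$ to $\Perf(R)$.

\begin{lemma}\label{L:adm}
Suppose $\Gamma_c(U;\cG)\to\Gamma_c(U';\cG)$ factors through a perfect complex whenever $U,U'$ are open and $\bar U\subseteq U'$. Then $\cG$ is admissible.
\end{lemma}

\begin{proof}
The right adjoint of $\Phi_\cG$ sends $Q$ to the sheaf $U\mapsto\Hom_R(\Gamma_c(U;\cG),Q)$. By assumption each stalk of this sheaf is a sequential colimit of complexes $\Hom_R(P_j,Q)$, with $P_j$ perfect and independent of $Q$. So the stalks commute with direct sums in $Q$. Equivalences of sheaves on a polyhedron are detected on stalks.
\end{proof}

\subsection*{Trace class operators}

Let $\cB$ be the algebra of bounded operators on $\ell^2$, and let $\cL\subseteq\cK$ be the ideals of trace class and of compact operators. Put
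$$
L:=\fib\bigl(K(\cB)\to K(\cB/\cL)\bigr).
$$
An invertible operator in $1+\cL$ has a class in $\pi_1L=K_1(\cB,\cL)$, and the Fredholm determinant defines a surjective homomorphism $\det:\pi_1L\to\C^\times$.

\begin{theorem}[Karoubi, Suslin--Wodzicki \cite{SW}, Corti\~nas--Thom \cite{CT}]
The fiber of $K(\cB)\to K(\cB/\cK)$ is the periodic complex $K$-theory spectrum $KU$. The resulting map $L\to KU$ is an isomorphism on $\pi_i$ for $i\le0$.
\end{theorem}

Since $\pi_1KU=0$, the fiber of $L\to KU$ has homotopy in positive degrees only. For connected $X$ this gives
\begin{equation}\label{E:LX}
\pi_0L[X]=KU_0(X),\qquad\pi_1L[X]=\pi_1L\oplus KU_1(X),
\end{equation}
where the last summand is the kernel of $\ev_\C$. It is a finitely generated group. For $\kappa\in KU_1(X)$ put $\langle E,\kappa\rangle:=\det\ev_E(\kappa)$. Then
\begin{equation}\label{E:amb}
\det\ev_E(t,\kappa)=\det(t)^{\rk E}\langle E,\kappa\rangle,\qquad(t,\kappa)\in\pi_1L[X].
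\end{equation}
Write $E^\dagger$ for the dual of the complex conjugate of $E$. If $E$ is unitary then $E^\dagger\cong E$.

\begin{lemma}\label{L:dual}
For $\kappa\in KU_1(X)$ we have $\overline{\langle E^\dagger,\kappa\rangle}=\langle E,\kappa\rangle^{-1}$.
\end{lemma}

\begin{proof}
The map $\ev_E$ is the classifying map $X_+\wedge L\to K(\C)\wedge L$ followed by the module structure. Passing to conjugate duals of vector spaces and of Hilbert spaces respects tensor products. It therefore induces compatible involutions of $K(\C)$ and $L$, which we denote by $\dagger$, and $\ev_{E^\dagger}(\kappa^\dagger)=\ev_E(\kappa)^\dagger$. On invertible operators the involution is $g\mapsto(g^*)^{-1}$, so it inverts and conjugates the determinant. It fixes unitaries, and the topological $K$-theory spectrum of a $C^*$-algebra is built from unitaries. Hence the induced involution of $KU$ is homotopic to the identity, and $\kappa^\dagger=\kappa$.
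\end{proof}

\subsection*{The regulator}

By \eqref{E:LX}, a class $x\in KU_0(X)$ is a homotopy class of module maps $\bK(X)\to L$. We obtain a natural pairing
\begin{equation}\label{E:reg}
\bK^{-1}(X)\times KU_0(X)\to\C^\times,\qquad\langle\xi,x\rangle:=\det x(\xi).
\end{equation}
The adjoint map $\bK^{-1}(X)\to\Hom(KU_0(X),\C^\times)=KU^0(X;\C^\times)$ is what we call the \emph{regulator}.

\begin{remark}
This remark explains the name and is not used in any proof. For $X=S^{2k}$ the regulator is the homomorphism $r_k:K_{2k+1}(\C)\to\C^\times$ which multiplies by a generator $y$ of $\pi_{-2k}L$ and takes the determinant. Every element of $K_{2k+1}(\C)$ lifts to Karoubi's relative $K$-theory. The relative Chern character is linear over the Goodwillie--Jones character, and on relative $K_1$ of $\cL$ its trace is the logarithm of the determinant. Thus $\log r_k$ is the relative Chern character times the trace of the character of $y$. As $y$ is inverse to the $k$-th power of the Bott element, this factor carries the period lattice onto $2\pi\ii\Z$. So $r_k$ is Karoubi's regulator, up to inversion. In particular, $\log|r_k|$ is a non-zero multiple of the Borel regulator \cite{K,Ta}, and $r_k$ is injective on the torsion subgroup by \cite{Su}.
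\end{remark}

\section{Higher Reidemeister torsion}\label{S:top}

Let $\pi:M\to B$ be a bundle of closed connected manifolds. Only its topological structure is used in the definitions below.

\subsection*{Euler structures}

The right adjoint of $\pi_*=\pi_!$ is $\pi^!$. It is $\pi^{-1}$ tensored with the shifted orientation sheaf of the fibers, so it preserves colimits. Hence $\pi_*$ is strongly continuous and induces the \emph{transfer}
$$
\trf:\bK(M)\to\bK(B),\qquad\trf^*:L[B]\to L[M].
$$
A flat bundle $E$ over $M$ is \emph{fiberwise acyclic} if $\pi_*E=0$. In this case there is a distinguished path from $\trf[E]$ to $0$.

\begin{definition}
An \emph{Euler structure} on $x\in KU_0(B)$ is an element $\e$ of $\pi_0\fib(\trf^*)$ which maps to $x$. It is represented by a point of $L[B]$ together with a path from its image in $L[M]$ to $0$.
\end{definition}

Let $E$ be fiberwise acyclic. The point $\ev_E(\trf^*x)=x(\trf[E])$ of $L$ is joined to $0$ by two paths, one from $\e$ and one from acyclicity. Together they form a loop $t(E,\e)\in\pi_1L$. We orient all such loops by the following rule. If $[V]-[V]$ is joined to $0$ first by the identity of $V$ and second by an automorphism $g$, then the loop is the class of $g$.

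\begin{definition}[Higher torsion]
We put $\tau(E,\e):=\det t(E,\e)\in\C^\times$.
\end{definition}

This is a homomorphism in $\e$. Two Euler structures $\e,\e'$ on the same class differ by an element of $\pi_1L[M]$. By \eqref{E:amb} there are $c\in\C^\times$ and $\kappa\in KU_1(M)$, independent of $E$, with
\begin{equation}\label{E:euldep}
\tau(E,\e')=\tau(E,\e)\,c^{\rk E}\langle E,\kappa\rangle .
\end{equation}

\subsection*{Torsion classes}

In two situations the loops can be formed in $\bK(B)$ already, and the numbers $\tau(E,\e)$ are regulators of a single class.

First, suppose a null-homotopy of the module map $\trf$ is given. It provides a class $\tau(E)\in\bK^{-1}(B)$ and an Euler structure $\e_x$ on every $x$, and $\tau(E,\e_x)=\langle\tau(E),x\rangle$.

Second, suppose $E_1$ and $E_2$ are fiberwise acyclic and a path from $[E_1]$ to $[E_2]$ in $\bK(M)$ is given. Its transfer and the two acyclicity paths form a loop $\tau(E_1,E_2)\in\bK^{-1}(B)$. The null-homotopy contained in an Euler structure $\e$ on $x$ can be applied along the given path. So it cancels from the quotient, and
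\begin{equation}\label{E:rel}
\tau(E_1,\e)/\tau(E_2,\e)=\langle\tau(E_1,E_2),x\rangle .
\end{equation}
If $E_1$ and $E_2$ have the same rank and finite holonomy, such a path exists for suitable multiples $E_1^{\oplus N}$ and $E_2^{\oplus N}$. Indeed, the classifying space of a finite group is rationally acyclic.

\subsection*{Handle decompositions}

Suppose $\emptyset=M_0\subseteq\dots\subseteq M_r=M$ is a fiberwise handle decomposition. That is, $M_j$ is obtained from $M_{j-1}$ by attaching a bundle $H_j$ of $\lambda_j$-handles over a finite covering $p_j:\Sigma_j\to B$, where $\Sigma_j\subseteq M$ consists of the centers. Let $o_j$ be the orientation bundle of the cores.

\begin{proposition}\label{P:handle}
The transfer is homotopic to
$$
\sum_j(-1)^{\lambda_j}K\bigl(F\mapsto p_{j*}(o_j\otimes F|_{\Sigma_j})\bigr).
$$
At a flat bundle $E$, the homotopy is the path which additivity assigns to the handle filtration of $\pi_*E$.
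\end{proposition}

\begin{proof}
The functor $\pi_*$ has a finite filtration with quotients $F\mapsto\Psi_j(F|_{H_j})$, where $\Psi_j$ is the direct image from $H_j$ to $B$ relative to the attaching region. Both $H_j$ and the attaching region are bundles of compact manifolds with boundary, so $\Psi_j$ is strongly continuous. Let $q:H_j\to\Sigma_j$ be the projection. By Theorem~\ref{T:Ef}, $q^{-1}$ induces an equivalence on $\bK$, and restriction to $\Sigma_j$ induces its inverse. Moreover, $\Psi_j(q^{-1}F)=p_{j*}(o_j\otimes F)[-\lambda_j]$. The first claim now follows from additivity. The second holds because $E|_{H_j}=q^{-1}(E|_{\Sigma_j})$.
\end{proof}

So the acyclicity path is the one determined by the family of filtered Morse complexes, which is the starting point of \cite{I}. Over a point, the proposition identifies $\trf$ with $\sum_j(-1)^{\lambda_j}\Sigma_j$ in $M_+\wedge K(\C)$. An Euler chain in the sense of \cite{T} then gives a null-homotopy. The class $\tau(E)\in\C^\times$ is the Reidemeister--Turaev torsion of the Morse complex, up to a factor $(\pm1)^{\rk E}$.

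\section{Ray--Singer torsion}\label{S:an}

From now on $\pi:M\to B$ is as in the introduction. We choose metrics on $B$ and on the fibers, and a horizontal distribution. They determine a metric on $M$.

\subsection*{The coupled complex}

Let $S^\pm$ be Hermitian vector bundles over $B$. Let $D:\Gamma(S^+)\to\Gamma(S^-)$ be of \emph{Dirac type}, that is, a first order differential operator whose symbol is unitary on unit covectors. Write $\Omega^q(M/B;S^\pm)$ for the vertical forms with values in $\pi^*S^\pm$, and $d$ for the vertical differential. If locally $D=\sum_ia_i\partial_i+b$, put
$$
\tilde D:=\sum_ia_i\,\mathrm{Lie}_{Y_i}+b,
$$
where $Y_i$ is the horizontal lift of $\partial_i$. On vertical forms $\mathrm{Lie}_{fY}=f\,\mathrm{Lie}_Y$ for functions $f$ on $B$, so $\tilde D$ is globally defined. It commutes with $d$. The \emph{coupled complex} is
$$
\Gamma(V^q):=\Omega^q(M/B;S^+)\oplus\Omega^{q-1}(M/B;S^-),\qquad\delta(u,v):=(du,\tilde Du-dv).
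$$
Let $\delta^*$ be the formal adjoint of $\delta$. The symbol of $\delta$ is the cone of the symbol of $D$ on the vertical Koszul complex. Hence $\Delta:=\delta\delta^*+\delta^*\delta$ has principal symbol $|\xi|^2$.

\begin{lemma}\label{L:res}
\begin{enumerate}
\item The sheaves of smooth sections of $(V,\delta)$ form a complex quasi-isomorphic to the inverse image under $\pi$ of $D:C^\infty_B(S^+)\to C^\infty_B(S^-)$. The same holds for sections with values in a Hilbert space.
\item The complex $(V,\delta^*)$ is isomorphic to the coupled complex of $D^*$, with degree $q$ corresponding to degree $n+1-q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is the Poincar\'e lemma along the fibers. For the second, note that differentiating a fiber integral along a vector field on $B$ amounts to applying the horizontal Lie derivative to the integrand. Integration by parts on $B$ thus shows that the vertical Hodge star conjugates $\tilde D^*$ into the lift of $D^*$. It conjugates $d^*$ into $\pm d$. The signs are absorbed by changing the signs of homogeneous components.
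\end{proof}

\subsection*{The torsion}

A differential operator $A$ has a \emph{twist} $A_E$ by any flat bundle $E$, given by $A\otimes1$ in parallel trivializations. We write $\delta_E$, $\delta^\sharp_E$ and $\Delta_E$ for the twists of $\delta$, $\delta^*$ and $\Delta$. No fiber metric on $E$ is involved.

Since $\Delta_E$ has principal symbol $|\xi|^2$, its spectrum is discrete, and every sector around the positive axis contains all but finitely many eigenvalues. The zeta regularized product ${\det}'$ of the non-zero eigenvalues is therefore defined and independent of the Agmon angle, see \cite{Sh} and \cite[Section~4]{BH}. Let $\Pi_E$ be the spectral projection onto the generalized kernel $\Omega_E(0)$. It has finite rank and smooth kernel, and commutes with $\delta_E$ and $\delta_E^\sharp$.

Let $E$ be fiberwise acyclic. By Lemma~\ref{L:res} and the projection formula, both $\delta_E$ and $\delta^\sharp_E$ are acyclic. So are their restrictions to the direct summand $\Omega_E(0)$. Choose contractions $\eta$ and $\eta^\sharp$ of these restrictions and put
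$$
T_0(E):=\det\Bigl((\delta_E^\sharp+\eta^\sharp)^{-1}(\delta_E+\eta):\Omega^\even_E(0)\to\Omega_E^\even(0)\Bigr).
$$
Other contractions change the two factors by unipotent maps, so $T_0(E)$ is well defined.

\begin{definition}[Analytic torsion]
We put
$$
T(E,D):=T_0(E)\prod_q{\det}'(\Delta_{E,q})^{(-1)^{q+1}q}\in\C^\times .
$$
\end{definition}

If $E$ is unitary, then $\Omega_E(0)=0$ and $T(E,D)$ is positive. In general $E^\dagger$ is fiberwise acyclic by Poincar\'e duality, and
\begin{equation}\label{E:Tdual}
T(E^\dagger,D)=\overline{T(E,D)}.
\end{equation}
Indeed, the adjoints of $\delta_E$, $\delta_E^\sharp$ and $\Delta_E$ are $\delta^\sharp_{E^\dagger}$, $\delta_{E^\dagger}$ and $\Delta_{E^\dagger}$. This settles the zeta determinants. For $T_0$ one uses in addition that $(\delta_E+\eta)^2=1+\eta^2$ is unipotent, and likewise for $\delta^\sharp_E$.

\section{A Cheeger--M\"uller formula for families}\label{S:CM}

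Let $[D]\in KU_0(B)$ be the $K$-homology class of $D$.

\begin{theorem}\label{T:main}
Let $\pi:M\to B$ be a smooth bundle of closed connected manifolds, with connected odd dimensional fibers and oriented vertical tangent bundle. Let $D$ be an operator of Dirac type on $B$.
\begin{enumerate}
\item There is an Euler structure $\e$ on $2[D]$ such that, for every fiberwise acyclic flat complex vector bundle $E$ over $M$,
$$
T(E,D)=\tau(E,\e).
$$
\item For every Euler structure $\e'$ on $2[D]$ there is $a>0$ such that, for all these $E$,
$$
T(E,D)^2=a^{2\rk E}\,\tau(E,\e')\,\overline{\tau(E^\dagger,\e')}.
$$
\end{enumerate}
\end{theorem}

Part (i) is proved in Section~\ref{S:proof}. It implies (ii), as follows. By \eqref{E:euldep} we have $\tau(E,\e')=T(E,D)c^{\rk E}\langle E,\kappa\rangle$. Applying this to $E^\dagger$ and using \eqref{E:Tdual} and Lemma~\ref{L:dual}, we get
$$
\overline{\tau(E^\dagger,\e')}=T(E,D)\,\bar c^{\,\rk E}\langle E,\kappa\rangle^{-1}.
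$$
Multiplying the two equations gives (ii) with $a=|c|^{-1}$.

In particular, $T(E,D)=a^{\rk E}|\tau(E,\e')|$ for unitary $E$. If the transfer is null-homotopic, (ii) reads
$$
T(E,D)=\pm a^{\rk E}\langle\tau(E),[D]\rangle\,\overline{\langle\tau(E^\dagger),[D]\rangle}.
$$

\begin{corollary}
Let $E_1$ and $E_2$ be fiberwise acyclic and of the same rank. Up to sign, $T(E_1,D)/T(E_2,D)$ depends only on the topological bundle $\pi$, on the two flat bundles and on $[D]$.
\end{corollary}

\begin{proof}
The constant in Theorem~\ref{T:main}(ii) cancels from the quotient. What remains does not involve the smooth structure or the metrics.
\end{proof}

\begin{corollary}
Let $E_1$ and $E_2$ be fiberwise acyclic, and let a path from $[E_1]$ to $[E_2]$ in $\bK(M)$ be given. Then
$$
T(E_1,D)/T(E_2,D)=\langle\tau(E_1,E_2),[D]\rangle^2 .
$$
The left hand sides, formed for all pull backs of $\pi$ and all Dirac operators, determine the regulator of $2\tau(E_1,E_2)$ in $KU^0(B;\C^\times)$.
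\end{corollary}

\begin{proof}
The formula follows from Theorem~\ref{T:main}(i) and \eqref{E:rel}. The class $\tau(E_1,E_2)$ is compatible with pull back, by proper base change. Finally, $KU_0(B)$ is generated by classes $f_*[D']$, where $f:B'\to B$ is smooth and $D'$ is a twisted Dirac operator on a closed spin$^c$ manifold $B'$, see \cite{BHS}.
\end{proof}

\subsection*{Circle bundles}

Let $J$ be a Hermitian line bundle with connection over $B$, and let $M$ be the quotient of its circle bundle by the $p$-th roots of unity. For $0<j<p$ there is a flat unitary line bundle $E_j$ over $M$ whose sections have Fourier components in the bundles $J^\nu$ with $\nu\equiv j$ modulo $p$. It is fiberwise acyclic. Let $D_\nu$ be $D$ coupled to $J^\nu$, and normalize the fiber metric so that $d$ acts on the $\nu$-th component by $\ii\nu$.

On this component $\Delta_0=\nu^2+D_\nu^*D_\nu$, $\Delta_2=\nu^2+D_\nu D_\nu^*$ and $\Delta_1=\Delta_0\oplus\Delta_2$. Hence $T(E_j,D)=\det\Delta_0/\det\Delta_2$. The non-zero eigenvalues of $D_\nu^*D_\nu$ and $D_\nu D_\nu^*$ cancel, which leaves
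$$
\log T(E_j,D)=-\frac d{ds}\Big|_{s=0}\sum_{\nu\equiv j}\ind(D_\nu)\,|\nu|^{-2s}.
$$
By the index theorem, $\ind(D_\nu)=\sum_k\nu^k\langle c_1(J)^k,\ch[D]\rangle/k!$. With $\theta=j/p$ we have
$$
\sum_{\nu\equiv j}\nu^k|\nu|^{-2s}=p^{k-2s}\bigl(\zeta(2s-k,\theta)+(-1)^k\zeta(2s-k,1-\theta)\bigr).
$$
By Hurwitz's formula the bracket vanishes at $s=0$, and its derivative there is $2\,k!\,\Re\bigl(\Li_{k+1}(e^{2\pi\ii\theta})/(2\pi\ii)^k\bigr)$. Therefore
$$
\log T(E_j,D)=-2\sum_{k\ge0}\Re\Bigl(\frac{\Li_{k+1}(e^{2\pi\ii j/p})}{(2\pi\ii)^k}\Bigr)\bigl\langle c_1(J^p)^k,\ch[D]\bigr\rangle .
$$
Up to normalization, these are the polylogarithms which occur in the higher torsion of circle bundles in \cite{I} and \cite{BL}.

\section{Proof of the formula}\label{S:proof}

\subsection*{Relative classes}

Let $X$ be a compact polyhedron and $\cE$ a set of flat vector bundles over $X$. Put
$$
W_\cE(X):=\pi_0\fib\Bigl(\ev:L[X]\to\prod_{E\in\cE}L\Bigr).
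$$
There is an exact sequence
\begin{equation}\label{E:seq}
\pi_1L[X]\xrightarrow{\ev}\prod_{E\in\cE}\pi_1L\xrightarrow{\partial}W_\cE(X)\to\pi_0L[X].
\end{equation}
An element of $W_\cE(X)$ is a point $y$ of $L[X]$ with paths from all $\ev_E(y)$ to $0$. Given a null-homotopy of $y$, the element is $\partial$ of the resulting loops. We orient these as in Section~\ref{S:top}, with the null-homotopy of $y$ coming first. Note that $W_\emptyset(X)=KU_0(X)$.

Let $\cC$ be the fiber product of the stable categories in the diagram
$$
\cA(X;\cB/\cL)\longrightarrow\prod_{E\in\cE}\Perf(\cB/\cL)\longleftarrow\prod_{E\in\cE}\Perf(\cB).
$$
Extension of scalars and the functors $\Gamma(X;E\otimes-)$ define a functor $\Theta:\cA(X;\cB)\to\cC$. By \eqref{E:char}, the fiber of $K(\Theta)$ maps to the total fiber of the square
$$
\begin{array}{ccc}
K(\cB)[X]&\longrightarrow&K(\cB/\cL)[X]\\
\downarrow&&\downarrow\\
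\prod_EK(\cB)&\longrightarrow&\prod_EK(\cB/\cL),
\end{array}
$$
which is the spectrum defining $W_\cE(X)$. This gives two kinds of classes in $W_\cE(X)$.

A sheaf $\cG$ with $\Theta\cG=0$ has a class $\langle\cG\rangle$. It depends only on the quasi-isomorphism type of $\cG$ and changes sign under the shift.

An isomorphism $g:\Theta\cG\to\Theta\cG'$ has a class $\langle g\rangle$, given by the point $[\cG]-[\cG']$ and the path $g$. It is additive for compositions and direct sums, and it vanishes if $g$ comes from an isomorphism $\cG\to\cG'$.

\subsection*{Sheaves of operators}

Now let $X$ be a closed connected Riemannian manifold. An \emph{$X$-module} is a separable Hilbert space $H$ on which $C^\infty(X)$ acts unitally by bounded operators. Sobolev spaces of sections are examples. We put $H_E:=C^\infty(X;E)\otimes_{C^\infty(X)}H$.

The space $P_H$ of bounded operators $\ell^2\to H$ is a finitely generated projective right $\cB$-module and a $C^\infty(X)$-module. Let $\cP_H$ be the associated fine sheaf of $\cB$-modules. Then $\Gamma(X;E\otimes\cP_H)=P_{H_E}$. If $\bar U\subseteq U'$, the map $\Gamma_c(U;\cP_H)\to\Gamma_c(U';\cP_H)$ factors through $P_H$ by means of a cutoff function. So $\cP_H$ is admissible by Lemma~\ref{L:adm}. Its stalks are filtered colimits of copies of $P_H$, hence flat. Therefore $\cP_H\otimes_\cB\cB/\cL$ is the fine sheaf associated with the bounded operators $\ell^2\to H$ modulo the trace class ones.

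A bounded operator $A:H\to H'$ is \emph{local} if $fAf'=0$ for all functions $f,f'$ with disjoint supports. It is \emph{pseudolocal} if all these products are of trace class. A local operator induces a map $\cP_H\to\cP_{H'}$. A pseudolocal operator induces a map of the sheaves tensored with $\cB/\cL$. Hence it has a twist $H_E\to H'_E$, defined modulo trace class and locally given by $A\otimes1$. If the kernel of $A$ is supported close to the diagonal, parallel transport along short geodesics defines an exact twist.

A \emph{system} $A:H\to H'$ is a pseudolocal operator, taken modulo trace class, together with bounded operators $A_E:H_E\to H'_E$, $E\in\cE$, which represent its twists. Systems form an additive category, and they define morphisms $\Theta\cP_H\to\Theta\cP_{H'}$. So an invertible system has a class $\langle A\rangle\in W_\cE(X)$. Operators with exact twists are regarded as systems. A local operator with local inverse has class zero. If an invertible system $A:H\to H$ is the identity modulo trace class, then by the definition of $\partial$,
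\begin{equation}\label{E:auto}
\langle A\rangle=\partial\bigl(([A_E])_{E\in\cE}\bigr).
\end{equation}

\begin{lemma}\label{L:fold}
Let $(C,\delta)$ be a bounded complex of $X$-modules with local differential, and let $\eta$ be a contraction of it consisting of systems. Then $\Theta\cP_C=0$ and
$$
\langle\cP_C\rangle=\langle\delta+\eta:C^\even\to C^\odd\rangle .
$$
\end{lemma}

\begin{proof}
The first claim is clear. For any bounded complex $C'$ of $X$-modules and systems, the filtration by degree gives a path in $K(\cC)$ from $[C']$ to $\sum_q(-1)^q[C'^q]$, and the latter point lifts to $K(\cA(X;\cB))$. So every contractible complex of this kind has a class in $W_\cE(X)$, which for $C$ is $\langle\cP_C\rangle$. This class is additive for direct sums. It equals $(-1)^q\langle g\rangle$ for an invertible system $g$ placed in degrees $q$ and $q+1$. The path is natural for isomorphisms of complexes. Hence the class is unchanged by isomorphisms whose components are unipotent triangular matrices or signed permutations of summands. As in the theory of Whitehead torsion, these operations, together with adding and removing identity complexes, fold $C$ into the two term complex $\delta+\eta$.
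\end{proof}

The proof of Theorem~\ref{T:main} rests on two propositions, which are proved in Sections~\ref{S:zeta} and~\ref{S:Khom}. For the first, let $\Delta$ be a differential operator on a vector bundle over $X$ with principal symbol $|\xi|^2$. The operators
$$
\hat\Delta_E:=\Delta_E(1-\Pi_E)+\Pi_E
$$
extend $\Delta$ to an invertible system $\hat\Delta:H^{s+2}\to H^s$ between Sobolev spaces.

\begin{proposition}\label{P:zeta}
For every $s\in\R$ there is $t\in\prod_E\pi_1L$ with $\langle\hat\Delta\rangle=\partial t$ and $\det t_E={\det}'(\Delta_E)$ for all $E\in\cE$.
\end{proposition}

For the second, let $\cG_D$ be the complex of sheaves on $B$ associated with $D:H^1(S^+)\to L^2(S^-)$, placed in degrees $0$ and $1$. A parametrix shows that it vanishes after tensoring with $\cB/\cL$.

\begin{proposition}\label{P:Khom}
We have $\langle\cG_D\rangle=[D]$ in $W_\emptyset(B)=KU_0(B)$.
\end{proposition}

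\subsection*{Proof of Theorem~\ref{T:main}(i)}

Let $X=M$, and let $\cE$ consist of one bundle from each isomorphism class of fiberwise acyclic flat bundles. Consider the complexes of $M$-modules
$$
C:=\Bigl(\bigoplus_qH^{-q}(V^q),\delta\Bigr),\qquad C^\sharp:=\Bigl(\bigoplus_qH^{q}(V^q),\delta^*\Bigr),
$$
where the $q$-th summand of $C^\sharp$ has degree $-q$. On the kernel of $\Pi_E$ put $\eta_E:=\delta_E^\sharp\Delta_E^{-1}$ and $\eta_E^\sharp:=\delta_E\Delta_E^{-1}$. On $\Omega_E(0)$ use the contractions chosen in Section~\ref{S:an}. Modulo smoothing operators, $\eta_E$ and $\eta^\sharp_E$ are the twists of $\delta^*Q$ and $\delta Q$, where $Q$ is a parametrix of $\Delta$. So they form systems, and these contract $C$ and $C^\sharp$. We compute $\langle\cP_C\rangle-\langle\cP_{C^\sharp}\rangle$ in two ways.

\emph{The analytic computation.} Let $U:C^\sharp\to C$ be the invertible system $(\hat\Delta_q)^q$ on sections of $V^q$. On such sections in the kernel of $\Pi_E$ we have
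$$
\delta_EU=\Delta_E^q\delta_E=U\eta_E^\sharp,\qquad\eta_EU=\Delta_E^{q-1}\delta_E^\sharp=U\delta_E^\sharp .
$$
On $\Omega_E(0)$ we have $U=1$. Hence
$$
(\delta+\eta)\,U^\even=U^\odd(\delta^*+\eta^\sharp)\,Z ,
$$
where the system $Z$ is the identity modulo operators of finite rank, and $\det Z_E=T_0(E)$. Lemma~\ref{L:fold} gives
$$
\langle\cP_C\rangle-\langle\cP_{C^\sharp}\rangle=\langle Z\rangle+\sum_q(-1)^{q+1}\bigl\langle(\hat\Delta_q)^q\bigr\rangle .
$$
By \eqref{E:auto} and Proposition~\ref{P:zeta} there is $t\in\prod_E\pi_1L$ with
\begin{equation}\label{E:first}
\langle\cP_C\rangle-\langle\cP_{C^\sharp}\rangle=\partial t,\qquad\det t_E=T(E,D).
\end{equation}

\emph{The topological computation.} Since $\pi_*E=0$ for $E\in\cE$, the composition $\ev\circ\trf^*$ has a distinguished null-homotopy. So $\trf^*$ lifts to a homomorphism
$$
\ell:KU_0(B)\to W_\cE(M).
$$
By the definition of the higher torsion, every Euler structure $\e$ on a class $x$ satisfies
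\begin{equation}\label{E:ell}
\ell(x)=\partial\bigl((t(E,\e))_{E\in\cE}\bigr).
\end{equation}
For a sheaf $\cG$ on $B$, the projection formula gives $\Phi_{\pi^{-1}\cG}=\Phi_\cG\circ\pi_*$, naturally in $\cG$ and in the coefficient ring. So $\pi^{-1}$ preserves admissibility and corresponds to $\trf^*$ under \eqref{E:char}. Moreover, the vanishing of $\Phi_{\pi^{-1}\cG}(E)$ is the one which comes from $\pi_*E=0$. With Proposition~\ref{P:Khom} we obtain $\langle\pi^{-1}\cG_D\rangle=\ell[D]$.

The complex $\cP_C$ contains the subcomplex of operators from $\ell^2$ to smooth sections. A parametrix preserves singular supports, so it acts on the quotient sheaves and contracts them. Hence the inclusion is a quasi-isomorphism. The same holds for $\cP_{C^\sharp}$, $\cG_D$ and $\cG_{D^*}$. The subcomplexes consist of smooth sections with values in the dual of $\ell^2$, so Lemma~\ref{L:res} gives
$$
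\cP_C\simeq\pi^{-1}\cG_D,\qquad\cP_{C^\sharp}\simeq\pi^{-1}\cG_{D^*}[n+1].
$$
As $n+1$ is even and $[D^*]=-[D]$, we conclude
\begin{equation}\label{E:second}
\langle\cP_C\rangle-\langle\cP_{C^\sharp}\rangle=\ell(2[D]).
\end{equation}

\emph{Conclusion.} By \eqref{E:first} and \eqref{E:second} we have $\ell(2[D])=\partial t$. Thus $\trf^*(2[D])=0$ by \eqref{E:seq}, and $2[D]$ has an Euler structure $\e_0$. By \eqref{E:ell} and \eqref{E:seq}, the family $(t_E-t(E,\e_0))_E$ is the image of an element of $\pi_1L[M]$. Changing the null-homotopy in $\e_0$ by this element gives an Euler structure $\e$ with $t(E,\e)=t_E$ for all $E$. Taking determinants gives $\tau(E,\e)=T(E,D)$. \qed

\section{Zeta determinants as Fredholm determinants}\label{S:zeta}

In this section we prove Proposition~\ref{P:zeta}. We will write a power of $\Delta$, modulo trace class, as a product of operators each of which is the identity outside a ball. The factors have class zero. The zeta determinant turns out to be the Fredholm determinant of the discrepancy.

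\subsection*{Operators supported in a ball}

We use Sobolev spaces $H^\mu$ whose order $\mu$ is a smooth function on $X$. They are $X$-modules. If $\mu=\mu'$ on an open set, then $H^\mu$ and $H^{\mu'}$ agree locally on that set.

\begin{lemma}\label{L:ball}
Let $Y\subseteq X$ be a small closed ball and $Y_0$ a compact subset of its interior. Let $\mu=\mu'$ outside $Y_0$. Suppose $G:H^\mu\to H^{\mu'}$ is an invertible pseudolocal operator with pseudolocal inverse, and the kernel of $G-1$ is supported in $Y_0\times Y_0$. Then $G$ is an invertible system and $\langle G\rangle=0$.
\end{lemma}

\begin{proof}
Put $\Gamma:=G-1$. From $G^{-1}-1=-\Gamma G^{-1}=-G^{-1}\Gamma$ we see that $G^{-1}$ has the same support property. Every $E$ is trivial near $Y$, so the twists of $G$ and $G^{-1}$ are inverse to each other.

Let $H_Y^\mu\subseteq H^\mu$ be the submodule of distributions supported in $Y$. Then $G$ restricts to an isomorphism $G_Y:H_Y^\mu\to H_Y^{\mu'}$. Choose smooth functions with $\alpha^2+\beta^2=1$, such that $\beta=1$ near $Y_0$ and $\beta$ is supported in the interior of $Y$. For $\nu,\nu'\in\{\mu,\mu'\}$ the formula
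$$
\rho(u,v):=(\alpha u+\beta v,\,-\beta u+\alpha v)
$$
defines a local isomorphism $H^\nu\oplus H_Y^{\nu'}\to H^{\nu'}\oplus H_Y^\nu$ with local inverse. Since $\alpha\Gamma=\Gamma\alpha=0$ and $\beta\Gamma=\Gamma\beta=\Gamma$, we have $\rho\circ(G\oplus1)=(1\oplus G_Y)\circ\rho$, and likewise for the twists. Hence $\langle G\rangle=\langle G_Y\rangle$.

The sheaves of $H_Y^\mu$ and $H_Y^{\mu'}$ are supported in $Y$. After trivializing each $E$ over $Y$, the twists of $G_Y$ become $G_Y\otimes1$, and $\ev_E$ on $L[Y]$ becomes $\ev_\C$ followed by tensoring with the fiber. So $\langle G_Y\rangle$ lies in the image of a homomorphism $W_{\{\C\}}(Y)\to W_\cE(X)$. The first group is zero, because $Y$ is contractible and $\ev_\C:L[Y]\to L$ is an equivalence.
\end{proof}

\subsection*{A factorization}

We recall the semiclassical calculus of variable order, see \cite[Appendix]{FRS} and \cite[Appendix~E]{DZ}. Symbols of order $\mu$ satisfy
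$$
|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}\langle\xi\rangle^{\mu(x)-|\beta|+(|\alpha|+|\beta|)/4}.
$$
Orders add under composition. An operator of order $\mu$ maps $H^{\nu+\mu}$ to $H^\nu$, with norm bounded by a power of $h^{-1}$. Away from the diagonal its kernel is smooth and $O(h^\infty)$. An elliptic operator is invertible for small $h$, and its inverse belongs to the calculus.

All our families depend continuously on $h>0$. We call a family \emph{negligible} if its kernels are smooth, depend continuously on $h$ in the $C^\infty$-topology, and are $O(h^\infty)$ with all derivatives.

\begin{lemma}\label{L:fact}
Let $m>0$ and $s\in\R$, and fix a vector bundle over $X$.
\begin{enumerate}
\item There is an invertible system $\Lambda:H^{s+m}\to H^s$ with $\langle\Lambda\rangle=0$, given by a classical pseudodifferential operator with principal symbol $|\xi|^m$.
\item Let $A$ be a differential operator with principal symbol $|\xi|^m$. There are $h_0>0$ and invertible systems $G(h):H^{s+m}\to H^s$, $0<h\le h_0$, with $\langle G(h)\rangle=0$ and the following property. For every $E$, the family $G_E(h)-A_E-h^{-m}$ is negligible, and the norm of $G_E(h)^{-1}$ is bounded by a power of $h^{-1}$.
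\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ much smaller than the injectivity radius. Choose a partition of unity $\varphi_1,\dots,\varphi_r$ whose supports have diameter at most $\varepsilon$, and put $\psi_j:=\varphi_1+\dots+\varphi_j$. Let $\Op_h$ be a left quantization with $\Op_h(1)=1$ whose kernels are supported within distance $\varepsilon$ of the diagonal. For $0\le j\le r$ put
$$
A_j:=\Op_h\bigl(\langle\xi\rangle^{m\psi_j}\bigr),\qquad A_{r+j}:=A_r+\psi_j\,(1+h^mA-A_r).
$$
Then $A_0=1$ and $A_{2r}=1+h^mA$. The operator $A_j$ is elliptic of order $m_j$, where $m_j=m\psi_j$ for $j\le r$ and $m_j=m$ for $j\ge r$. For $j\ge r$ this holds because its principal symbol is a convex combination of $\langle\xi\rangle^m$ and $1+|\xi|^m$. The kernel of $A_j-A_{j-1}$ has its first variable in the support of a single $\varphi_i$.

For small $h$, let $Q_j$ be $A_j^{-1}$ with its kernel cut off at distance $\varepsilon$ from the diagonal. Put
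$$
G_j:=1+(A_j-A_{j-1})Q_{j-1}:H^{s+m-m_{j-1}}\to H^{s+m-m_j}.
$$
The kernel of $G_j-1$ is supported in the square of a ball of radius $4\varepsilon$. The operator
$$
R_j:=A_j-G_jA_{j-1}=(A_j-A_{j-1})(1-Q_{j-1}A_{j-1})
$$
is negligible and supported within $3\varepsilon$ of the diagonal. So $G_j$ is elliptic. Hence it is invertible for $h\le h_0$, with inverse in the calculus, where $h_0$ does not depend on $E$. Lemma~\ref{L:ball} gives $\langle G_j\rangle=0$. The inverse of $G_{j,E}$ is the twist of $G_j^{-1}$, so it is polynomially bounded.

The identity $A_j=G_jA_{j-1}+R_j$ involves only operators supported close to the diagonal. It therefore holds for the twists as well. By induction, $A_{j,E}-G_{j,E}\cdots G_{1,E}$ is negligible for all $j$. For (ii) take $G(h):=h^{-m}G_{2r}\cdots G_1$. For (i), which does not involve $A$, take $\Lambda:=h^{-m}G_r\cdots G_1$ with $h$ fixed.
\end{proof}

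\subsection*{Proof of Proposition~\ref{P:zeta}}

We may enlarge $\cE$ so that it contains the trivial line bundle $\C$. Choose $N$ with $2N>\dim X$. We have $\hat\Delta=\hat\Delta^{-N}\hat\Delta^{N+1}$ on suitable Sobolev spaces. Also, ${\det}'(\Delta_E^k)={\det}'(\Delta_E)^k$, since almost all eigenvalues lie in an arbitrarily narrow sector. So it suffices to prove the analogous statement for $A:=\Delta^k$ and the system $\hat A:=\hat\Delta^k:H^{s+m}\to H^s$, where $m=2k>\dim X$. The inclusion $H^{s+m}\to H^s$ is then of trace class.

Let $G(h)$ be as in Lemma~\ref{L:fact}(ii). It agrees with $A$ modulo trace class. So the Fredholm determinants
$$
w_E(h):=\det\bigl(G_E(h)G_E(h_0)^{-1}\bigr)
$$
are defined and continuous in $h$. We claim that
\begin{equation}\label{E:w}
w_E(h)=w_\C(h)^{\rk E}.
\end{equation}
Indeed, $\langle G(h)G(h_0)^{-1}\rangle=0$. By \eqref{E:auto}, \eqref{E:seq} and \eqref{E:amb} there is $\kappa(h)\in KU_1(X)$ with
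$$
w_E(h)/w_\C(h)^{\rk E}=\langle E,\kappa(h)\rangle .
$$
The left hand side is continuous on $(0,h_0]$ and equals $1$ at $h_0$. The right hand side takes only countably many values. This proves \eqref{E:w}.

Put $\lambda:=h^{-m}$, and write $\det_\zeta$ for the zeta regularized determinant. The non-zero eigenvalues $\nu_i$ of $A_E$ satisfy $\sum_i|\nu_i|^{-1}<\infty$. So, see \cite{V,BFK}, for large $\lambda$ we have
\begin{equation}\label{E:voros}
\frac{\det_\zeta(A_E+\lambda)}{{\det}'(A_E)}=\lambda^{\rk\Pi_E}\prod_i\Bigl(1+\frac\lambda{\nu_i}\Bigr)=\det\bigl((A_E+\lambda)\hat A_E^{-1}\bigr).
\end{equation}
Next, $A_E$ is locally the direct sum of $\rk E$ copies of $A$. Since the coefficients of the heat expansion are local, the function
$$
\vartheta(u):=\Tr e^{-uA_E}-\rk E\cdot\Tr e^{-uA}
$$
is $O(u^\infty)$ as $u\to0$. It grows at most exponentially as $u\to\infty$. Hence
\begin{equation}\label{E:heat}
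\frac{\det_\zeta(A_E+\lambda)}{\det_\zeta(A+\lambda)^{\rk E}}=\exp\Bigl(-\int_0^\infty e^{-\lambda u}\vartheta(u)\,\frac{du}u\Bigr)\to1\qquad\text{as $\lambda\to\infty$.}
\end{equation}
Finally, Lemma~\ref{L:fact}(ii) gives
\begin{equation}\label{E:negl}
\det\bigl((A_E+\lambda)G_E(h)^{-1}\bigr)=1+O(h^\infty).
\end{equation}

Now consider the number
$$
c_E:=\frac{\det\bigl(\hat A_EG_E(h_0)^{-1}\bigr)}{{\det}'(A_E)},
$$
which does not depend on $h$. Insert $A_E+\lambda$ and $G_E(h)$ into the numerator. By \eqref{E:voros}, \eqref{E:negl}, \eqref{E:w} and \eqref{E:heat},
$$
c_E=\frac{w_E(h)\,(1+O(h^\infty))}{\det_\zeta(A_E+\lambda)}=\Bigl(\frac{w_\C(h)}{\det_\zeta(A+\lambda)}\Bigr)^{\rk E}(1+o(1))\qquad\text{as $h\to0$.}
$$
Comparison with the case $E=\C$ gives $c_E=c_\C^{\rk E}$.

Since $\langle G(h_0)\rangle=0$, equation \eqref{E:auto} shows that $\langle\hat A\rangle=\partial t'$, where $t'_E=[\hat A_EG_E(h_0)^{-1}]$. We have just seen that $\det t'_E={\det}'(A_E)\,c_\C^{\rk E}$. Choose $t_0\in\pi_1L$ with $\det t_0=c_\C$ and put $t:=t'-\ev(t_0,0)$. Then $\partial t=\langle\hat A\rangle$ by \eqref{E:seq}, and $\det t_E={\det}'(A_E)$ by \eqref{E:amb}. \qed

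\section{The class of the Dirac operator}\label{S:Khom}

It remains to prove Proposition~\ref{P:Khom}. Take $X=B$ and $\cE=\emptyset$. Let $\Lambda:H^1(S^+)\to L^2(S^+)$ be as in Lemma~\ref{L:fact}(i). By Lemma~\ref{L:fold},
$$
\langle\cG_D\rangle=\langle D\rangle=\langle D\Lambda^{-1}\rangle .
$$
The operator $D\Lambda^{-1}:L^2(S^+)\to L^2(S^-)$ has order zero, and on unit covectors it has the same symbol as $D$. So it is a Fredholm module representing $[D]$. By \eqref{E:LX}, its class can be computed with $\cK$ in place of $\cL$.

For a compact polyhedron $Y$, let $\mathcal Q(Y)$ be the following additive category. Its objects are the unital $*$-representations of $C(Y)$ on separable Hilbert spaces. Its morphisms are the operators which commute with $C(Y)$ up to compact operators, taken modulo compact operators. The construction $H\mapsto\cP_H\otimes_\cB\cB/\cK$ of Section~\ref{S:proof} works for these modules and commutes with direct images. Together with \eqref{E:char} it gives a natural transformation
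\begin{equation}\label{E:paschke}
K(\mathcal Q(Y))\to K(\cB/\cK)[Y]\simeq Y_+\wedge\Sigma KU .
\end{equation}
The class $\langle D\Lambda^{-1}\rangle$ is the image of the element of $K_1(\mathcal Q(B))$ defined by the isomorphism $D\Lambda^{-1}$. Here the classes of the objects are trivialized by the Eilenberg swindle $H\oplus(\ell^2\otimes H)\cong\ell^2\otimes H$, which consists of local isomorphisms.

Every object of $\mathcal Q(Y)$ is a summand of one of the form $\ell^2\otimes H$, whose endomorphisms form a properly infinite $C^*$-algebra. For such algebras, algebraic and topological $K$-theory agree in all degrees \cite[Theorem~3.2]{CP}. By Paschke duality \cite{HR,BEL}, the source of \eqref{E:paschke} is therefore analytic $K$-homology shifted by one, and the element defined by $D\Lambda^{-1}$ is $[D]$. Thus \eqref{E:paschke} is a natural transformation of excisive, homotopy invariant functors. For a point it is the identity of $K(\cB/\cK)$. So it is inverse to the assembly map, that is, it is the usual identification of analytic $K$-homology with $KU$-homology. This proves Proposition~\ref{P:Khom} and completes the proof of Theorem~\ref{T:main}. \qed

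\begin{thebibliography}{BH2}

\bibitem[BHS]{BHS} P.~Baum, N.~Higson and T.~Schick, \emph{On the equivalence of geometric and analytic $K$-homology}, Pure Appl. Math. Q. 3 (2007).

\bibitem[BG]{BG} J.-M.~Bismut and S.~Goette, \emph{Families torsion and Morse functions}, Ast\'erisque 275 (2001).

\bibitem[BL]{BL} J.-M.~Bismut and J.~Lott, \emph{Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc. 8 (1995).

\bibitem[BZ]{BZ} J.-M.~Bismut and W.~Zhang, \emph{An extension of a theorem by Cheeger and M\"uller}, Ast\'erisque 205 (1992).

\bibitem[BEL]{BEL} U.~Bunke, A.~Engel and M.~Land, \emph{Paschke duality and assembly maps}, arXiv:2107.02843.

\bibitem[BFK]{BFK} D.~Burghelea, L.~Friedlander and T.~Kappeler, \emph{Meyer--Vietoris type formula for determinants of elliptic differential operators}, J. Funct. Anal. 107 (1992).

\bibitem[BH]{BH} D.~Burghelea and S.~Haller, \emph{Complex valued Ray--Singer torsion}, arXiv:math/0604484.

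\bibitem[BH2]{BH2} D.~Burghelea and S.~Haller, \emph{Complex valued Ray--Singer torsion II}, arXiv:math/0610875.

\bibitem[CM]{CM} S.~Cappell and E.~Miller, \emph{Complex valued analytic torsion for flat bundles and for holomorphic bundles with $(1,1)$ connections}, arXiv:0810.4833.

\bibitem[C]{C} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. 109 (1979).

\bibitem[Cl]{Cl} D.~Clausen, \emph{Three perspectives on Deligne cohomology}, lectures, 2024.

\bibitem[CK]{CK} A.~Connes and M.~Karoubi, \emph{Caract\`ere multiplicatif d'un module de Fredholm}, $K$-Theory 2 (1988).

\bibitem[CP]{CP} G.~Corti\~nas and N.~C.~Phillips, \emph{Algebraic $K$-theory and properly infinite $C^*$-algebras}, arXiv:1402.3197.

\bibitem[CTa]{CTa} G.~Corti\~nas and G.~Tartaglia, \emph{Trace class operators, regulators, and assembly maps in $K$-theory}, arXiv:1305.1771.

\bibitem[CT]{CT} G.~Corti\~nas and A.~Thom, \emph{Comparison between algebraic and topological $K$-theory of locally convex algebras}, Adv. Math. 218 (2008).

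\bibitem[DWW]{DWW} W.~Dwyer, M.~Weiss and B.~Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. 190 (2003).

\bibitem[DZ]{DZ} S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

\bibitem[E]{E} A.~Efimov, \emph{$K$-theory and localizing invariants of large categories}, arXiv:2405.12169.

\bibitem[FRS]{FRS} F.~Faure, N.~Roy and J.~Sj\"ostrand, \emph{Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances}, Open Math. J. 1 (2008).

\bibitem[G]{G} S.~Goette, \emph{Morse theory and higher torsion invariants I, II}, arXiv:math/0111222, math/0305287.

\bibitem[Ha]{Ha} O.~Harr, \emph{Whitehead torsion and the kernel of assembly}, arXiv:2604.19208.

\bibitem[HR]{HR} N.~Higson and J.~Roe, \emph{Analytic $K$-homology}, Oxford University Press, 2000.

\bibitem[I]{I} K.~Igusa, \emph{Higher Franz--Reidemeister torsion}, AMS/IP Stud. Adv. Math. 31, 2002.

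\bibitem[K]{K} M.~Karoubi, \emph{Homologie cyclique et $K$-th\'eorie}, Ast\'erisque 149 (1987).

\bibitem[KNP]{KNP} A.~Krause, T.~Nikolaus and P.~P\"utzst\"uck, \emph{Sheaves on manifolds}, lecture notes, 2024.

\bibitem[L]{L} J.~Lott, \emph{The Ray--Singer torsion}, arXiv:2309.05688.

\bibitem[MZ]{MZ} X.~Ma and W.~Zhang, \emph{Eta-invariants, torsion forms and flat vector bundles}, Math. Ann. 340 (2008).

\bibitem[M]{M} W.~M\"uller, \emph{Analytic torsion and $R$-torsion of Riemannian manifolds}, Adv. Math. 28 (1978).

\bibitem[N]{N} T.~Nikolaus, \emph{Continuous $K$-theory and geometric topology}, lectures, Copenhagen, 2024.

\bibitem[PY]{PY} M.~Puchol and J.~Yan, \emph{Generalized Morse functions, excision and higher torsions}, arXiv:2407.17100.

\bibitem[PZZ]{PZZ} M.~Puchol, Y.~Zhang and J.~Zhu, \emph{A comparison between the Bismut--Lott torsion and the Igusa--Klein torsion}, arXiv:2105.11985.

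\bibitem[RS]{RS} D.~Ray and I.~Singer, \emph{$R$-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. 7 (1971).

\bibitem[RoS]{RoS} J.~Roe and P.~Siegel, \emph{Sheaf theory and Paschke duality}, arXiv:1210.6420.

\bibitem[Sh]{Sh} M.~Shubin, \emph{Pseudodifferential operators and spectral theory}, Springer, 2001.

\bibitem[SZ]{SZ} G.~Su and W.~Zhang, \emph{A Cheeger--M\"uller theorem for symmetric bilinear torsions}, Chin. Ann. Math. Ser. B 29 (2008).

\bibitem[Su]{Su} A.~Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl. Algebra 34 (1984).

\bibitem[SW]{SW} A.~Suslin and M.~Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. 136 (1992).

\bibitem[Ta]{Ta} G.~Tamme, \emph{The relative Chern character and regulators}, arXiv:1007.1385.

\bibitem[T]{T} V.~Turaev, \emph{Euler structures, nonsingular vector fields, and torsions of Reidemeister type}, Math. USSR-Izv. 34 (1990).

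\bibitem[V]{V} A.~Voros, \emph{Spectral functions, special functions and the Selberg zeta function}, Comm. Math. Phys. 110 (1987).

\end{thebibliography}

\end{document}
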